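\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mbq}{\mathbb{Q}}
\newcommand{\mbz}{\mathbb{Z}}
\newcommand{\mbr}{\mathbb{R}}
\newcommand{\mbc}{\mathbb{C}}
\newcommand{\mbf}{\mathbb{F}}
\newcommand{\gl}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\LL}{\mathbf{L}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\title{Traces of Frobenius do not concentrate in any short progression.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
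\begin{abstract}
Let $E$ be an elliptic curve over $\mbq$ without complex
multiplication. Using interpolation determinants on Kuga--Satake
varieties, we show that the trace of Frobenius $a_p$ lies in a given
arithmetic progression with $H$ terms for $O(H^{1/2}X^{3/4+\ve})$
primes $p \leq X$. The bound is unconditional, and it saves a power of
$X$ whenever $H \leq X^{1/2-\delta}$. As applications we obtain an
upper bound in the Chebotarev theorem for the division fields of $E$
that holds at every level, and we show that $|a_p| > p^{1/2-\delta}$
for all but $O(X^{1-\delta/2+\ve})$ primes $p \leq X$.
\end{abstract}

\section{Introduction.} \label{intro}

Fix an elliptic curve $E$ over $\mbq$ without complex multiplication,
with minimal discriminant $\Delta_E$. For $N \geq 1$ let
\[
\phi_{N,E} : G_\mbq \rightarrow GL_2(\mbz/N\mbz)
\]
be the Galois representation on $E[N]$. If $p \nmid N\Delta_E$, then
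$\phi_{N,E}(\mathrm{Frob}_p)$ has trace $a_p$ modulo $N$, where
\[
a_p = p+1-|E(\mbf_p)|, \qquad |a_p| \leq 2\sqrt{p}.
\]
Serre \cite{serre72} proved that the image of $\phi_{N,E}$ has index
bounded independently of $N$. One therefore expects the integers $a_p$
to be well spread out, both in residue classes and in size. To measure
this we put, for $\mc{A} \subset \mbz$,
\[
\pi_E(X;\mc{A}) := |\{ p \leq X : p \nmid \Delta_E, \; a_p \in \mc{A} \}|.
\]
Lang and Trotter \cite{lt} conjecture that each single value is taken
$O(X^{1/2}/\log X)$ times. Three kinds of sets $\mc{A}$ have been much
studied.

The first is a residue class modulo $N$, which is the subject of the
Chebotarev theorem. On average over $E$, Duke \cite{duke} and Jones
\cite{jones} obtain square root cancellation in that theorem, and Jones
uses it to show that almost all elliptic curves are Serre curves. His
error term grows like $N^4$. For a fixed curve and prime $N$, the
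Generalized Riemann Hypothesis (GRH) and Artin's conjecture give an
error term of about $N^{3/2}X^{1/2}$ \cite{mms}, which is trivial once
$N > X^{1/3}$. The zero-free half-planes in the recent preprints
\cite{openai} and \cite{liu} can replace GRH in such arguments, at the
price of a shorter range of $N$.

The second is a single value $r$. For $r=0$, Elkies \cite{elkies}
proves
\begin{equation} \label{elkiesbound}
\pi_E(X;\{0\}) \ll_E X^{3/4}.
\end{equation}
For $r \neq 0$ the Chebotarev method, begun by Serre \cite{serre81},
gives $X \log\log X/\log^2 X$ with the classical zero-free regions
\cite{tz}, and the exponent $4/5$ under GRH \cite{mms}, \cite{zywina}.
Rouse and Thorner \cite{rt} reach the exponent $3/4$ for semistable
$E$ by assuming the Riemann Hypothesis for every symmetric power
$L$-function of $E$.

The third is an interval around $0$, as in the problem of Atkin and
Serre on lower bounds for Fourier coefficients. Gafni, Thorner and Wong
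\cite{gtw} show that $|a_p| > 2\sqrt{p}\,\log\log p/\sqrt{\log p}$ for
almost all $p$. Their bound for the exceptional set saves a power of
$\log X$.

All three sets are arithmetic progressions. In this paper we bound
$\pi_E(X;\mc{A})$ for every progression $\mc{A}$, by a method that uses
neither the Chebotarev theorem nor any $L$-function.

\section{Acknowledgment.}

Several ideas below are borrowed. Elkies \cite{elkies} bounds a set of
primes by means of small endomorphisms of the reductions of $E$.
Playing congruences modulo many primes against a height is the
principle of Gallagher's larger sieve \cite{gallagher}. We use it in
the form of a determinant, as do Laurent \cite{laurent}, Heath-Brown
\cite{hb} and Salberger \cite{salberger}. Our abelian varieties come
from the construction of Kuga and Satake \cite{ks}. The device of
enlarging a Hodge structure in order to produce many polarized objects
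from a single one is familiar from Zarhin's trick and from its analogue
for K3 surfaces \cite{charles}.

\section{Statement of Results.}

The main result is the following.

\begin{theorem} \label{main}
Let $E$ be an elliptic curve over $\mbq$ without complex
multiplication, and let $\ve > 0$. For every $X \geq 2$ and every
arithmetic progression $\mc{A} \subset \mbz$ with $H$ terms,
\[
\pi_E(X;\mc{A}) \ll H^{1/2} X^{3/4+\ve}.
\]
The implied constant depends only on $E$ and $\ve$.
\end{theorem}

The whole range of $a_p$ is a progression with about $4\sqrt{X}$ terms,
and for it the theorem is sharp up to $X^\ve$. For every progression
which is shorter than this by a power of $X$, the theorem saves a power
of $X$. Such a statement cannot be had by adding up the conditional
bounds for single values quoted above, since the sum is trivial as soon
as $H > X^{1/4}$.

Our first application is to the Chebotarev theorem. For a conjugacy
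class $\mc{C} \subset GL_2(\mbz/N\mbz)$, let $\pi_E(X;N,\mc{C})$ be the
number of primes $p \leq X$, $p \nmid N\Delta_E$, for which
$\phi_{N,E}(\mathrm{Frob}_p)$ lies in $\mc{C}$. The traces $a_p$ of
these primes belong to a progression with at most $4\sqrt{X}/N+1$
terms.

\begin{corollary} \label{chebotarev}
Uniformly for all levels $N \geq 1$ and all classes $\mc{C}$,
\[
\pi_E(X;N,\mc{C}) \ll_{E,\ve} \frac{X^{1+\ve}}{N^{1/2}} + X^{3/4+\ve}.
\]
The same bound holds for the union of all classes of a given trace.
\end{corollary}

Our second application is to small values of $a_p$. Here we take
$\mc{A}$ to be the set of integers of absolute value at most
$X^{1/2-\delta}$.

\begin{corollary} \label{atkinserre}
For $0 \leq \delta \leq 1/2$,
\[
|\{ p \leq X : |a_p| \leq p^{1/2-\delta} \}| \ll_{E,\ve} X^{1-\delta/2+\ve}.
\]
\end{corollary}

At the other extreme, $H=1$, the theorem extends the exponent in
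\eqref{elkiesbound} to every trace, uniformly in the trace. This is
below the exponent $4/5$ known under GRH. We do not reach the exponent
$1/2$ of Lang and Trotter, and we prove no lower bounds.

The proof runs as follows. We construct a large set $Z$ of pairs
$(A,v)$, where $A$ is a principally polarized abelian variety isogenous
to a fixed power of $E$ and $v$ is an endomorphism of $\Lie A$. The
reduction of $E$ modulo $p$ has an endomorphism of trace zero which
acts on the tangent space as multiplication by $a_p$. Because of this,
$Z$ collapses to a much smaller set modulo each prime with
$a_p \in \mc{A}$. Over $\mbc$, on the other hand, modular forms of
weight about $H^{1/2}X^{3/4}$ take independent values on a positive
proportion of $Z$. A determinant of such values is then nonzero, of
controlled height, and highly divisible by all the primes we wish to
count.

Section \ref{reduction} reduces Theorem \ref{main} to a special class
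of progressions, and section \ref{construction} constructs $Z$. We
study $Z$ modulo $p$ in section \ref{modp} and over $\mbc$ in section
\ref{interpolation}. Section \ref{determinant} combines the two.

\section{Reduction to proper progressions.} \label{reduction}

Fix $0 < \delta < 1/4$. From now on implied constants may depend on $E$
and $\delta$, and $X$ is large in terms of these. Put
$B := \lfloor X^\delta \rfloor$. It will be convenient to write
progressions in the form
\begin{equation} \label{progression}
\mc{A} = \{ r + qj : 0 \leq j \leq H \}, \qquad q \geq 1, \quad H \geq 0,
\end{equation}
so that the number of terms is now $H+1$.

\begin{definition}
The progression \eqref{progression} is \emph{proper} if it is contained
in $[-2\sqrt{X},2\sqrt{X}]$ and the map $(u,u') \mapsto ru+qu'$ is
injective on the integer pairs with $|u| \leq B$, $|u'| \leq HB$.
\end{definition}

A proper progression does not contain $0$, as one sees by taking
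$(u,u') = (1,j)$.

\begin{proposition} \label{proper}
If $\mc{A}$ is proper, then
$\pi_E(X;\mc{A}) \ll (H+1)^{1/2}X^{3/4+3\delta}$.
\end{proposition}

Let us deduce Theorem \ref{main}. We may assume that
$\mc{A} \subset [-2\sqrt{X},2\sqrt{X}]$ and that $\mc{A}$ is not
proper. Then $ru+qu'=0$ for some coprime $u,u'$ with $0<|u| \leq 2B$
and $|u'| \leq 2HB$. With $q_0 = \gcd(r,q)$ we have $q = q_0|u|$ and
$|r| = q_0|u'|$. Hence
\[
\mc{A} \subset \{ q_0 j : |j| \leq j_0 \}, \qquad
j_0 := \min(4HB, \lfloor 2\sqrt{X}/q_0 \rfloor).
\]
Split the integers from $1$ to $j_0$ into consecutive intervals
$[j,j+H']$, where $H' = \min(\lfloor j/(4B) \rfloor, j_0-j) \leq H$.
There are $O(B\log X)$ of these. Since $2H'B<j$, each of them becomes a
proper progression when multiplied by $q_0$ or by $-q_0$. Proposition
\ref{proper} and \eqref{elkiesbound} now give
$\pi_E(X;\mc{A}) \ll (H+1)^{1/2}X^{3/4+5\delta}$. As $\delta$ is
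arbitrarily small, the theorem follows.

The rest of the paper proves Proposition \ref{proper}. We fix a proper
progression \eqref{progression}, integers $n$ and $m$ depending only on
$\delta$, and a power $M$ of $2$, such that
\begin{equation} \label{parameters}
n \equiv 2 \bmod 8, \qquad m = n-24 > 145/\delta, \qquad
8B\sqrt{X} \leq M < 16B\sqrt{X}.
\end{equation}
Since $|r| \leq 2\sqrt{X}$ and $qH \leq 4\sqrt{X}$, we have
$HB \leq M$, and the set
\[
\mc{U} := \{ ru+qu' : |u| \leq B, \; |u'| \leq HB \}
\]
is contained in $[-M,M]$. Its size is $|\mc{U}| \ll (H+1)B^2$.

\section{Abelian varieties isogenous to a power of $E$.} \label{construction}

For a quadratic form $Q$ we write $(x,y) = Q(x+y)-Q(x)-Q(y)$. Dual
lattices and discriminants refer to this pairing. A lattice is called
\emph{unimodular} if $Q$ is integral on it and it equals its dual. A
subscript $\ell$ denotes completion at the prime $\ell$. We fix an
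embedding $\ol{\mbq} \subset \mbc$.

\subsection{The Kuga--Satake construction.}

Let $V = H_1(E(\mbc),\mbq)$. Choose generators $v_1$ and $v_2$ of the
subgroups of $H_1(E(\mbc),\mbz)$ on which complex conjugation acts by
$+1$ and by $-1$. Together they span a subgroup of index at most $2$.
With a suitable choice of sign, the ratio of the corresponding periods
is
\[
\tau = it, \qquad t > 0.
\]
Let $W$ be the space of endomorphisms of $V$ of trace zero, written in
the basis $v_1,v_2$ as
\[
\gl = \begin{pmatrix} \gl_0 & \gl_1 \\ \gl_2 & -\gl_0 \end{pmatrix},
\qquad Q(\gl) := \det \gl = -\gl_0^2-\gl_1\gl_2.
\]
The lattice $W_\mbz$ of integral matrices has discriminant $2$. We will
use the two elements
\[
\omega_0 = \begin{pmatrix} -\tau & -\tau^2 \\ 1 & \tau \end{pmatrix},
\qquad
\chi = \begin{pmatrix} 0 & \tau \\ 1/\tau & 0 \end{pmatrix}
\]
of $W_\mbc$. The image of $\omega_0$ is the kernel of
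$V_\mbc \rightarrow \Lie E_\mbc$, and $\chi$ induces the identity on
$\Lie E_\mbc$. One has $Q(\omega_0) = (\omega_0,\chi) = 0$ and
$(\omega_0,\ol{\omega}_0) = -4t^2$.

Form the orthogonal sum $\LL = W \oplus W^\perp$, where
$W^\perp = \mbq^{n-1}$ carries the sum of squares. It has an orthogonal
basis
\[
e_1, e_2, f_1, \dots, f_n, \qquad Q(e_j) = -1, \quad Q(f_j) = 1.
\]
The sum of two hyperbolic planes and $(n-2)/8$ copies of $E_8$ contains
an orthogonal system with the same norms. We may therefore fix a
unimodular lattice $L \subset \LL$ containing this basis.

The Clifford algebra of a unimodular $\mbz$-lattice is an Azumaya
algebra over $\mbz$, and hence a maximal order in a matrix algebra over
$\mbq$. In particular, consider the $\mbq$-algebra with anticommuting
generators $J,\gamma_1,\dots,\gamma_{n-1}$ satisfying $J^2=-1$ and
$\gamma_j^2=1$. It comes from the sum of one hyperbolic plane and
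$(n-2)/8$ copies of $E_8$, so it equals $\End(S)$ for a vector space
$S$ of dimension $g = 2^{n/2}$. The generators generate a finite group,
and we give $S$ an invariant positive definite rational form. Then $J$
is skew and the $\gamma_j$ are symmetric.

Identify $\mc{S} := V \otimes S$ with $H_1(E^g(\mbc),\mbq)$. The
product $\psi$ of the Riemann form on $V$ and the form on $S$ is a
Riemann form on $\mc{S}$. Let $\gl \in W$ act on $\mc{S}$ by
$\gl \otimes J$, and let $y \in W^\perp$ act by
$1 \otimes \sum y_j\gamma_j$. We regard $\LL$ in this way as a subspace
of $\End(\mc{S})$, and $W^\perp$ as a subspace of
$\End(S) = \End(E^g) \otimes \mbq$. Every $x \in \LL$ satisfies
$x^2 = Q(x)$ and is self-adjoint for $\psi$. Comparing dimensions, we
see that $\End(\mc{S})$ is the Clifford algebra of $\LL$.

Consequently, a unimodular lattice $L' \subset \LL$ stabilizes a
lattice $\Lambda(L') \subset \mc{S}$, which is unique up to a scalar.
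The same uniqueness holds over each $\mbz_\ell$. The $\psi$-dual of
$\Lambda(L')$ is also stable under $L'$, so a positive multiple of
$\psi$ is a perfect pairing on $\Lambda(L')$. Thus $\Lambda(L')$ is the
homology of a principally polarized abelian variety $A(L')$ isogenous
to $E^g$.

If $\rho \in SO(\LL)$ is the product of the reflections in
$x_1,\dots,x_{2j}$, we call $\tilde{\rho} = x_1 \cdots x_{2j}$ a
\emph{lift} of $\rho$. It satisfies
$\tilde{\rho} x \tilde{\rho}^{-1} = \rho(x)$ for $x \in \LL$, it
multiplies $\psi$ by a scalar, and it is determined by $\rho$ up to a
scalar. We use the same term for other quadratic spaces and other
fields.

\subsection{Defining the set $Z$.}

Let $c_1,\dots,c_m$ be linear forms in $\gl_0,\gl_1,\gl_2$ with integer
coefficients in $[0,M/(10m)]$. The quadratic form
\[
M^2(3\gl_0^2+\gl_1^2+\gl_1\gl_2+\gl_2^2) - \sum_{j \leq m} c_j(\gl)^2
\]
has an integral, diagonally dominant matrix. It is therefore a
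combination, with non-negative integer coefficients, of three squares
$(\gl_i \pm \gl_j)^2$ and the three squares $\gl_i^2$. By the four
square theorem it is the sum of the squares of $24$ integral linear
forms $c_{m+1},\dots,c_n$. Make one such choice for each
$(c_1,\dots,c_m)$, and define $F : W_\mbz \rightarrow L$ by
\begin{equation} \label{defF}
F(\gl) = 2M\gl_0\, e_1 + M(\gl_1+\gl_2)\, e_2 + \sum_{j \leq n} c_j(\gl) f_j.
\end{equation}
Then $Q(F(\gl)) = M^2Q(\gl)$, and the coefficients of $F$ are $O(M)$.

\begin{definition}
Let $Z$ be the set of triples $P = (F,u,u')$ in which $F$ is as in
\eqref{defF}, the vectors $u,u' \in \mbz f_1 + \dots + \mbz f_m$ are
orthogonal to $F(W)$, and their coordinates satisfy $|u_j| \leq B$ and
$|u'_j| \leq HB$. For such a triple we put $k := ru+qu'$.
\end{definition}

The coordinates $k_1,\dots,k_m$ lie in $\mc{U}$. Since $\mc{A}$ is
proper, $P$ is determined by the pairs $(c_j,k_j)$ with $j \leq m$.

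For fixed $F$, the form $\sum u_jc_j$ takes $O(M^6)$ values as $u$ runs
over $\{0,\dots,B\}^m$. Taking differences in a largest fiber gives
$\gg B^mM^{-6}$ admissible vectors $u$, and the same argument applies
to $u'$. Hence
\begin{equation} \label{sizeZ}
|Z| \gg M^{3m-12}B^m(HB+1)^m, \qquad \log |Z| \ll \log M.
\end{equation}

By Witt's theorem, $F/M$ extends to some $\rho_F \in SO(\LL)$. We
choose the extension as in the usual proof of that theorem: the three
vectors of an orthogonal basis of $W$ are moved into place one after
another, each by at most two reflections. If necessary we start with
the reflection in a fixed vector of $W^\perp$ to make the total number
even. In this way $\rho_F$ has a lift $\tilde{\rho}_F$ which is a
product of at most six vectors of $L$ with coordinates $M^{O(1)}$. Put
\[
L_F := \rho_F^{-1}(L), \qquad
\Lambda(L_F) := \tilde{\rho}_F^{-1}\Lambda(L), \qquad
A_F := A(L_F),
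\]
and note that
\begin{equation} \label{containsW}
M W_\mbz \subset L_F.
\end{equation}
The vectors $\rho_F^{-1}(u)$ and $\rho_F^{-1}(u')$ lie in
$L_F \cap W^\perp$. To $P \in Z$ we attach the element
\[
\alpha_P := J + M^{-1}\rho_F^{-1}(k) \; \in \; \End(S) = \End(A_F) \otimes \mbq
\]
and its differential $d\alpha_P \in \End(\Lie A_F)$.

\begin{lemma} \label{basic}
There is a number field $K$, unramified at the primes not dividing
$6\Delta_E$, over which all the $A_F$ are defined and semistable, and
over which their polarizations and their isogenies with $E^g$ are
defined. Moreover:
\begin{itemize}
\item[1.] For odd $\ell$ we have
$\Lambda(L_F)_\ell = T_\ell E \otimes S_{F,\ell}$, where the lattice
$S_{F,\ell} \subset S_\ell$ is stable under $J$ and under
$L_F \cap W^\perp$.
\item[2.] The stable Faltings height satisfies $h(A_F) \leq O(\log M)$.
\item[3.] We have $M^3\alpha_P \in \End(A_F)$. At every complex
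embedding of $K$, the operator norm of $d\alpha_P$ for the metric given
by the polarization is $O(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
The matrices
$\left(\begin{smallmatrix} 1&0\\0&-1 \end{smallmatrix}\right)$,
$\left(\begin{smallmatrix} 0&1\\1&0 \end{smallmatrix}\right)$,
$\left(\begin{smallmatrix} 0&1\\-1&0 \end{smallmatrix}\right)$
have product $-1$, so the product of their actions on $\mc{S}$ is
$1 \otimes J$. By \eqref{containsW}, $M^3J$ preserves $\Lambda(L_F)$,
and hence so does $M^3\alpha_P$. For odd $\ell$ it follows that
$\Lambda(L_F)_\ell$ is stable under $J$ and under $\gl \otimes 1$ for
all $\gl \in W_\mbz$. These $\gl$ generate $\End(T_\ell E)$, which
proves 1.

In particular $\Lambda(L_F)_\ell$ is Galois stable for odd $\ell$. So
we may take $K = \mbq(E[3 \cdot 2^j])$ with $j \geq 2$ large enough
that every $\Lambda(L_F)_2$ is stable under the Galois group of $K$.
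Semistability holds because $E[12]$ is rational over $K$.

The lattice $\Lambda(L)$ has index $|\det \tilde{\rho}_F| = M^{O(1)}$
in $\Lambda(L_F)$. An isogeny of degree $d$ raises the Faltings height
by at most $\frac{1}{2}\log d$ \cite[Lemma 5]{faltings}, and this gives
2. Finally, the Rosati involution satisfies $J^\dagger J = 1$ and
$y^\dagger y = Q(y)$ for $y \in W^\perp$. The operator norm in 3 is
thus at most $1+Q(k)^{1/2}/M \leq 1+\sqrt{m}$.
\end{proof}

\section{The set $Z$ modulo $p$.} \label{modp}

In this section $p \leq X$ is a prime with $p \nmid 6\Delta_E$ and
$a_p \in \mc{A}$. Fix a prime $\mathfrak{p}$ of $K$ above $p$. A bar
over an abelian variety denotes its reduction at $\mathfrak{p}$, viewed
over $\ol{\mbf}_p$.

\begin{proposition} \label{collapse}
The pairs $(\ol{A}_F, d\alpha_P)$ with $P \in Z$, each consisting of a
principally polarized abelian variety and an endomorphism of its Lie
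algebra, fall into
\[
O\left( M^{3n+36}(HB+1)^n \right)
\]
isomorphism classes.
\end{proposition}

By \eqref{parameters} and \eqref{sizeZ}, this number is
\begin{equation} \label{fewclasses}
\ll M^{144}B^{-m}|Z| \ll X^{-1}|Z|.
\end{equation}
To prove the proposition we attach to each $P$ an invariant built from
a positive definite lattice. We count the possible invariants, and then
show that the invariant determines the isomorphism class.

\subsection{An invariant of $P$.}

Write $a = a_p = r+qj$ with $0 \leq j \leq H$, and $D = 4p-a^2$. Since
$a \neq 0$ and $p \geq 5$, neither $a$ nor $D$ is divisible by $p$. Let
$\phi_p$ be the Frobenius endomorphism of $\ol{E}$, and put
\[
w := a - 2\phi_p.
\]
This endomorphism has trace zero and degree $D$, and it acts on
$\Lie \ol{E}$ as multiplication by $a$.

For $\ell \neq p$ we identify the Tate modules of $E$ and $\ol{E}$, so
that $w \in W_\ell$. There is a unique positive rational number $b$,
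which is a unit at $p$, such that $w_0 := w/b$ is a primitive vector of
$W_{\mbz,\ell}$ for all $\ell \neq p$. We have $2b \in \mbz$, and
$D_0 := Q(w_0) = D/b^2$ is a positive integer not exceeding $16X$.

Let $w$ act on $\ol{E}^g$ by $w \otimes J$, in agreement with our
convention for $W$, and consider
\[
U := \mbq w \oplus W^\perp \subset \End(\ol{E}^g) \otimes \mbq.
\]
This is a positive definite quadratic space of dimension $n$. For
$\ell \neq p$ we have $\LL_\ell = U_\ell \oplus \Pi_\ell$, where
$\Pi_\ell$ is the plane orthogonal to $w$ in $W_\ell$. At $p$, the
lattice $W_{\mbz,p}$ is unimodular, so \eqref{containsW} gives
$L_{F,p} = W_{\mbz,p} \oplus Y_F$ with $Y_F \subset W^\perp_p$
unimodular. Define a lattice $\Gamma_F \subset U$ by
\[
\Gamma_{F,\ell} = L_{F,\ell} \cap U_\ell \quad (\ell \neq p), \qquad
\Gamma_{F,p} = \mbz_p w \oplus Y_F.
\]
It agrees with $\mbz w_0 \oplus (L_F \cap W^\perp)$ at all odd primes,
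and it is unimodular at $p$. Its elements preserve the Tate modules of
$\ol{A}_F$ and the $p$-divisible group
\begin{equation} \label{pdivisible}
\ol{A}_F[p^\infty] = \ol{E}[p^\infty] \otimes S_{F,p}.
\end{equation}
Thus $\Gamma_F \subset \End(\ol{A}_F)$.

For $\ell \neq p$ put $\Pi_{F,\ell} = L_{F,\ell} \cap \Pi_\ell$. The
lattices $\Pi_{F,\ell}$ and $\Gamma_{F,\ell}$ are orthogonal
complements of each other in the unimodular lattice $L_{F,\ell}$. Hence
the quotients $L_{F,\ell}/(\Pi_{F,\ell} \oplus \Gamma_{F,\ell})$ form
the graph of an isomorphism
\[
\iota_F : \bigoplus_{\ell \neq p} \Pi_{F,\ell}^\vee/\Pi_{F,\ell}
\longrightarrow \Gamma_F^\vee/\Gamma_F.
\]
The lattices $L_{F,\ell}$ for $\ell \neq p$ can be recovered from the
$\Pi_{F,\ell}$, $\Gamma_F$ and $\iota_F$.

Finally, define two vectors of $\Gamma_F$ by
\[
x_P := Mw - D\rho_F^{-1}(u), \qquad x'_P := \rho_F^{-1}(u'-ju).
\]
On $\Lie \ol{A}_F = \Lie \ol{E} \otimes S_{F,p}$ the element
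$w \otimes J$ acts as $aJ$, and $D$ acts as $-a^2$. As
$k = au + q(u'-ju)$, we obtain the identity on which the argument
rests:
\begin{equation} \label{key}
M\, d\alpha_P = a^{-1}\, dx_P + q\, dx'_P \quad \text{ on } \Lie \ol{A}_F.
\end{equation}

\begin{definition}
The \emph{invariant} of $P$ consists of the family
$(\Pi_{F,\ell})_{\ell \neq p}$ together with the $SO(U)$-orbit of
$(\Gamma_F,\iota_F,x_P,x'_P)$.
\end{definition}

Proposition \ref{collapse} is the combination of the next two lemmas.

\subsection{Counting the invariants.}

\begin{lemma}
The number of invariants is $O(M^{3n+36}(HB+1)^n)$.
\end{lemma}
\begin{proof}
Put $\Delta := 4M^4D_0$, so that $\Delta \leq M^6$. The discriminant of
$W_{\mbz,\ell} \cap \Pi_\ell$ divides $2(w_0,w_0) = 4D_0$. By
\eqref{containsW}, $\Pi_{F,\ell}$ lies between
$M(W_{\mbz,\ell} \cap \Pi_\ell)$ and its dual. So the family
$(\Pi_{F,\ell})$ corresponds to a subgroup of a fixed abelian group
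with two generators and order at most $\Delta$. There are at most
$\Delta^2$ such subgroups. It also follows that $\Gamma_F$ has
discriminant at most $\Delta$, and that once $(\Pi_{F,\ell})$ and
$\Gamma_F$ are given there are at most $\Delta^2$ choices of $\iota_F$.

Next we count the lattices. A Minkowski reduced Gram matrix of
$\Gamma_F$ has diagonal entries $g_1 \leq \dots \leq g_n$ with
$g_1 \cdots g_n \ll \Delta$, and its entries in the $i$th row are at
most $g_i$ in absolute value. There are $O(\Delta^{3/2})$ possible
diagonals. Each can be completed in
\[
\ll \prod_i g_i^{n-i} \leq (g_1 \cdots g_n)^{(n-1)/2}
\]
ways. Hence the $\Gamma_F$ lie in $O(\Delta^{n/2+1})$ orbits under
$SO(U)$.

It remains to count the vectors in a given lattice $\Gamma_F$. We
measure length by $Q^{1/2}$. Nonzero vectors of $\Gamma_F$ have length
at least $1$, so a coset of $\Gamma_F$ has at most $(2R+1)^n$ points of
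length at most $R$. This leaves $O((HB+1)^n)$ choices for $x'_P$.

For $x_P$ we first claim that $Mw_0/D_0 \in \Gamma_F^\vee$. This is
clear at $p$. Let $\ell \neq p$ and $x = sw_0+y \in \Gamma_{F,\ell}$,
with $s \in \mbq_\ell$ and $y \in W^\perp_\ell$. Since $x$ pairs
integrally with $MW_\mbz$, we have
$Msw_0 \in W_{\mbz,\ell}^\vee \subset \frac{1}{2}W_{\mbz,\ell}$. As
$w_0$ is primitive, $(x,Mw_0/D_0) = 2Ms$ is integral, and the claim is
proved. Therefore
\[
\frac{2x_P}{bD_0} = \frac{2Mw_0}{D_0} - 2b\,\rho_F^{-1}(u) \in \Gamma_F^\vee,
\qquad
Q\left(\frac{2x_P}{bD_0}\right) = \frac{4(M^2+DQ(u))}{D_0} \ll \frac{M^2}{D_0}.
\]
Here we used $DQ(u) \leq 4mXB^2 \ll M^2$. The dual lattice consists of
at most $\Delta$ cosets of $\Gamma_F$, and $M^2 \geq D_0$. So there are
$O(\Delta (M^2/D_0)^{n/2})$ choices for $x_P$.

Altogether the number of invariants is
\[
\ll \Delta^{n/2+6}\left(\frac{M^2}{D_0}\right)^{n/2}(HB+1)^n
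\ll M^{3n+36}(HB+1)^n. \qedhere
\]
\end{proof}

\subsection{The invariant determines the reduction.}

\begin{lemma}
If $P = (F,u,u')$ and $P_1 = (F_1,u_1,u_1')$ have the same invariant,
then $(\ol{A}_F,d\alpha_P)$ and $(\ol{A}_{F_1},d\alpha_{P_1})$ are
isomorphic.
\end{lemma}
\begin{proof}
Let $\theta \in SO(U)$ carry the data of $P$ to those of $P_1$. Choose
a lift $\tilde{\theta}$, which is a product of vectors of $U$ and hence
a quasi-isogeny of $\ol{E}^g$. We show that at each prime a scalar
multiple of $\tilde{\theta}$ is an isomorphism from $\ol{A}_F$ to
$\ol{A}_{F_1}$.

Let $\ell \neq p$. Conjugation by $\tilde{\theta}$ acts as $\theta$ on
$U_\ell$ and trivially on $\Pi_\ell$. It therefore carries $L_{F,\ell}$
to $L_{F_1,\ell}$. By the uniqueness of stable lattices,
$\tilde{\theta}\Lambda(L_F)_\ell$ is a scalar multiple of
$\Lambda(L_{F_1})_\ell$.

Now consider $p$. Over $\mbz_p$, with $p$ odd, two unimodular lattices
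in the same space are isometric, and the orthogonal group of a
unimodular lattice is generated by reflections in lattice vectors of
unit norm \cite[\S 92]{omeara}. So we can choose
$\theta_1 \in SO(W_p^\perp)$ with $\theta_1Y_F = Y_{F_1}$. A lift
$\tilde{\theta}_1 \in \End(S_p)$ conjugates $L_{F,p}$ to $L_{F_1,p}$,
and thus carries $S_{F,p}$ to a scalar multiple of $S_{F_1,p}$. The
element $\theta_2 = \theta_1^{-1}\theta$ lies in $SO(\Gamma_{F,p})$. It
has a lift $\tilde{\theta}_2$ which is a product of vectors of
$\Gamma_{F,p}$ of unit norm, and these are automorphisms of
\eqref{pdivisible}. As $\tilde{\theta}$ is a scalar multiple of
$\tilde{\theta}_1\tilde{\theta}_2$, the assertion holds at $p$ as well.

The scalars are units at almost all primes. Hence a rational multiple
$\varphi$ of $\tilde{\theta}$ is an isomorphism
$\ol{A}_F \rightarrow \ol{A}_{F_1}$. It respects the polarizations up
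to a positive rational factor, and the factor is $1$ because both are
principal. Conjugation by $\varphi$ carries $x_P$ and $x'_P$ to
$x_{P_1}$ and $x'_{P_1}$. By \eqref{key}, conjugation by $d\varphi$
carries $d\alpha_P$ to $d\alpha_{P_1}$.
\end{proof}

\section{Interpolation on $Z$.} \label{interpolation}

We now turn to the complex place. The relevant degree will be
\[
\Omega := M^{3/2}|\mc{U}|^{1/2}(\log M)^{10}.
\]

\subsection{A lemma in two variables.}

The hypothesis that $E$ has no complex multiplication enters
Proposition \ref{proper} only through the following transcendence
measure of Masser \cite[Chapter I]{masser}.

\begin{theorem} \label{masserthm}
Let $\tau$ be a ratio of fundamental periods of an elliptic curve over
$\ol{\mbq}$ without complex multiplication, and let $d \geq 1$ and
$\ve > 0$. There is a constant $c > 0$ such that
$|\tau - \alpha| > c\exp(-(\log h)^{3+\ve})$ for every algebraic number
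$\alpha$ of degree at most $d$ and naive height at most $h$, where
$h \geq 3$.
\end{theorem}

This applies to our $\tau$, which belongs to a curve isogenous to $E$.
For integers $b,d$ write
\[
\beta(b,d) = bt + d/t, \qquad \eta(b,d) = d/t - bt.
\]
If $bd > 0$ then $|\eta(b,d)| \geq |\tau - i\sqrt{d/b}|$, and for the
other nonzero pairs $|\eta(b,d)| \gg 1$. Thus
\begin{equation} \label{etalower}
|\eta(b,d)| \geq \exp(-(\log M)^4) \quad \text{ for } (b,d) \neq (0,0), \;\; |b|,|d| \leq M.
\end{equation}
Let $\Sigma \subset \mbc^2$ be the set of points
\[
(z,y) = \big( a + i\beta(b,d), \; \eta(b,d) + ik \big),
\qquad a,b,d \in \{0,\dots,M\}, \quad k \in \mc{U}.
\]
Such a point determines $(a,b,d,k)$.

\begin{lemma} \label{twovariables}
For each $\xi \in \Sigma$ there are a number $0 < \mu_\xi \leq 1$ and
an entire function $\Phi_\xi$ on $\mbc^2$ such that
\[
\mu_\xi\Phi_\xi(\xi) = 1, \qquad
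|\mu_{\xi'}\Phi_\xi(\xi')| \leq \exp(-(\log M)^2) \quad \text{ for } \xi' \in \Sigma, \; \xi' \neq \xi,
\]
and such that, for each fixed $C$, we have
$\log|\Phi_\xi| \leq O_C(\Omega)$ on $|z|,|y| \leq CM$.
\end{lemma}
\begin{proof}
Put $T = (3M/|\mc{U}|)^{1/2} \geq 1$ and
$\sigma = \lceil T(\log M)^{10} \rceil$. Let $\mc{N}$ be the set of
pairs $(b,d) \neq (0,0)$ with
\[
|b|,|d| \leq M, \qquad |\beta(b,d)| \leq T(\log M)^5, \qquad |\eta(b,d)| \leq 2.
\]
The points $(\beta,\eta)$ form a fixed lattice in $\mbr^2$, so
$|\mc{N}| \ll T(\log M)^5$. Define
\[
\Psi(z,y) = \frac{\sin \pi z}{\pi z} \left( \frac{\sin y}{y} \right)^{\sigma}
\prod_{(b,d) \in \mc{N}} \left( 1 - \frac{y}{\eta(b,d)} \right).
\]
Then $\Psi(0,0)=1$. For $y \ll M$, \eqref{etalower} gives
\begin{equation} \label{Psibound}
|\Psi(z,y)| \leq \min(1,|y|^{-1})^\sigma
\exp\left( \pi|\im z| + \sigma|\im y| + O(T(\log M)^9) \right).
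\end{equation}

We offset the growth in the imaginary directions by convex weights. For
$k \in \mc{U}$ put
\[
\varphi(k) = 2\sum_{l \in \mc{U}} |k-l|, \qquad
s_k = 2\sum_{l \in \mc{U}} \sgn(k-l).
\]
Each summand of $\varphi$ is convex, and by considering the summand
$l=k$ separately we find that
\[
\varphi(k') - \varphi(k) - s_k(k'-k) \geq 2|k'-k|.
\]
For $\xi = (z_\xi,y_\xi)$ with $\im z_\xi = \beta$ and
$\im y_\xi = k$, set $\mu_\xi = \exp(-\beta^2/T - \sigma\varphi(k))$
and
\[
\Phi_\xi(z,y) = \mu_\xi^{-1}\,\Psi(z-z_\xi,y-y_\xi)
\exp\left( -\frac{2i\beta}{T}(z-z_\xi) - i\sigma s_k(y-y_\xi) \right).
\]
Clearly $\mu_\xi\Phi_\xi(\xi)=1$. On $|z|,|y| \leq CM$ we have
\[
\log|\Phi_\xi| \leq O_C(M^2/T + \sigma|\mc{U}|M) = O_C(\Omega).
\]

Now let $\xi' \neq \xi$, and let $(a,b,d,k)$ denote the difference of
the parameters of $\xi'$ and $\xi$. Write $\beta = \beta(b,d)$ and
$\eta = \eta(b,d)$. By \eqref{Psibound},
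\[
|\mu_{\xi'}\Phi_\xi(\xi')| \leq \min(1,|\eta|^{-1})^\sigma
\exp\left( \pi|\beta| - \frac{\beta^2}{T} - \sigma|k| + O(T(\log M)^9) \right).
\]
The quantity $\pi|\beta|-\beta^2/T$ never exceeds $\pi^2T/4$. Hence the
right side is at most $\exp(-\frac{1}{3}T(\log M)^{10})$ if $k \neq 0$,
or if $|\eta| > 2$, or if $|\beta| > T(\log M)^5$. In the remaining
cases $k=0$, and either $(b,d) \in \mc{N}$, or $(b,d)=(0,0)$ and $a$ is
a nonzero integer. In both of these cases $\Psi(\xi'-\xi) = 0$.
\end{proof}

\subsection{Modular forms.}

Let $\mc{X}$ be the complex manifold of pairs
$(\omega,v) \in \LL_\mbc^2$ such that
\[
Q(\omega) = 0, \qquad (\omega,\ol{\omega}) < 0, \qquad (\omega,v) = 0,
\]
and such that the $e_1$-coordinates of $\omega$ and $v$ are $-2\tau$
and $0$. Its dimension is $2n$. To such a pair we attach
\[
A_\omega := \mc{S}_\mbc/(\omega\mc{S}_\mbc + \Lambda(L)).
\]
Up to a scalar, $\omega$ is the image of $\omega_0$ under an element of
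$SO(\LL_\mbr)$, and a lift of that element multiplies $\psi$ by a real
number. So $A_\omega$ is an abelian variety, principally polarized by a
multiple of $\psi$, and it varies holomorphically with $\omega$. Since
$v$ anticommutes with $\omega$, it induces an endomorphism of
$\Lie A_\omega = \mc{S}_\mbc/\omega\mc{S}_\mbc$.

Each isomorphism class of pairs $(A_\omega,v)$ arises from at most
countably many points of $\mc{X}$. To see this, recall that the product
of two nonzero vectors in a Clifford algebra can vanish only if they
are proportional. Hence the subspace $\omega\mc{S}_\mbc$ determines
$\omega$, and the induced endomorphism determines $v$, given our
normalization of the $e_1$-coordinates. The claim follows because
$\Lambda(L)$ has only countably many automorphisms.

For $P \in Z$, the endomorphism $d\alpha_P$ of
$\Lie A_F = \mc{S}_\mbc/\omega_0\mc{S}_\mbc$ is induced by the vector
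$\chi + M^{-1}\rho_F^{-1}(k)$. Therefore $\tilde{\rho}_F$ identifies
$(A_F,d\alpha_P)$ with the pair attached to the point
\[
\xi_P := M^{-1}\big( F(\omega_0), \; F(\chi)+k \big) \in \mc{X}.
\]
These points have bounded coordinates and satisfy
$(\omega,\ol{\omega}) = -4t^2$. They thus lie in a compact subset of
$\mc{X}$ which depends only on $E$ and $n$.

Denote the $f_j$-coordinates on $\mc{X}$ by $\omega_j$ and $v_j$, and
put
\[
\zeta_j := \big( -M\omega_j/\tau, \; iMv_j \big) : \mc{X} \rightarrow \mbc^2.
\]
If $j \leq m$ and $c_j = a\gl_0+b\gl_1+d\gl_2$, then
\begin{equation} \label{inSigma}
\zeta_j(\xi_P) = \big( a+i\beta(b,d), \; \eta(b,d)+ik_j \big) \in \Sigma.
\end{equation}
In particular, $P$ is determined by
$\zeta_1(\xi_P),\dots,\zeta_m(\xi_P)$.

We need algebraic functions on $\mc{X}$. Fix a toroidal
compactification over $\mbz$ of the moduli stack $\mc{A}_g$ of
principally polarized abelian varieties \cite[Chapter IV]{fc}. It is
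proper and carries a semi-abelian scheme extending the universal
abelian scheme. Let $\Lie$ be its Lie algebra and
$\mc{L} = \det \Lie^\vee$. By a \emph{form} of weight $\kappa$ and
degree $d$ we mean a global section over $\mbz$ of
\[
\mc{L}^{\kappa} \otimes \bigoplus_{j \leq d} \Sym^j(\End(\Lie)^\vee).
\]
Thus a form $s$ assigns to a pair $(A,v)$, with $v \in \End(\Lie A)$,
an element $s(A,v)$ of $\mc{L}_A^\kappa$ which is polynomial in $v$.
Over $\mbc$ we give $\mc{L}_A$ the Faltings metric.

\begin{lemma} \label{forms}
For each $\xi_0 \in \mc{X}$ there are forms $s_0,\dots,s_l$, of a
common weight $\kappa$ and degree $d$, with the following properties.
\begin{itemize}
\item[1.] For all complex pairs $(A,v)$ we have
$\|s_i(A,v)\| \ll (1+\|v\|)^d$.
\item[2.] The form $s_0$ does not vanish at $\xi_0$, and $\xi_0$ is an
isolated point of its fiber under $x := (s_1/s_0,\dots,s_l/s_0)$.
\end{itemize}
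\end{lemma}
\begin{proof}
A power of $\mc{L}$ descends to an ample bundle on the minimal
compactification of $\mc{A}_g$ \cite[Chapter V]{fc}. So there is a cusp
form $f$ over $\mbz$ which does not vanish at $\xi_0$, and the locus
$f \neq 0$ in the coarse moduli space over $\mbq$ is affine. The coarse
moduli space of pairs $(A,v)$ with $f(A) \neq 0$ is then affine as
well. Let $x_1,\dots,x_l$ generate its coordinate ring. For suitable
positive integers $c$ and $e$, each $cf^ex_i$ extends to a form. Put
$s_0 = cf^{e+1}$ and $s_i = cf^{e+1}x_i$.

The homogeneous parts of the $s_i$ are vector-valued cusp forms. Their
Petersson norms are bounded, which gives 1. The $x_i$ separate
isomorphism classes of pairs, so the fibers of $x$ in $\mc{X}$ are
countable analytic sets. Such sets are discrete, which gives 2.
\end{proof}

\begin{proposition} \label{rank}
Let $\xi_0$ and $x$ be as in Lemma \ref{forms}. There are a
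neighborhood $\mc{V}$ of $\xi_0$ and a constant $C$, both independent
of $X$ and $\mc{A}$, with the following property. If
$Z' = \{P \in Z : \xi_P \in \mc{V}\}$, then the matrix formed by the
values of the monomials in $x$ of degree at most $C\Omega$ at the
points $\xi_P$, $P \in Z'$, has rank at least $|Z'|/C$.
\end{proposition}
\begin{proof}
Translating $x$ does not affect the rank, so assume $x(\xi_0)=0$.
Choose holomorphic coordinates $y_1,\dots,y_{2n}$ centered at $\xi_0$
and valid on a neighborhood of the polydisc $|y| \leq 1$. Since $\xi_0$
is isolated in its fiber, the local ring of $\mc{X}$ at $\xi_0$ is
finite over the ring of convergent power series in $x$. Hence, near
$\xi_0$, each $y_i$ satisfies a monic equation of some degree $e$ whose
coefficients are bounded holomorphic functions of $x$ on a polydisc
$|x| \leq r_0$. Let $\mc{V}$ be a neighborhood on which these equations
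hold and on which $|y| \leq 1/2$ and $|x| \leq r_0/2$.

Suppose that $G$ is holomorphic on $|y| \leq 1$ with
$\log|G| \leq O(\Omega)$. Its Taylor polynomial of a suitable degree
$O(\Omega)$ approximates it on $\mc{V}$ to within $\exp(-\Omega)$, and
has coefficients at most $\exp(O(\Omega))$. Using the monic equations,
we rewrite this polynomial as
\[
\sum_{\nu \in \{0,\dots,e-1\}^{2n}} y^\nu G_\nu(x).
\]
Multiplying an expression of this shape by some $y_i$ and reducing
increases the size of its coefficients by at most a constant factor. So
$\log|G_\nu| \leq O(\Omega)$ on $|x| \leq r_0$. We may now truncate the
Taylor series of each $G_\nu$ at degree $O(\Omega)$. It follows that on
$\mc{V}$ the function $G$ is within $O(\exp(-\Omega))$ of a linear
combination of the functions
\begin{equation} \label{mixedmonomials}
y^\nu x^\gamma, \qquad \nu \in \{0,\dots,e-1\}^{2n}, \quad |\gamma| \leq C\Omega.
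\end{equation}

We apply this to the functions $G_P$, where
\[
G_P := \prod_{j \leq m} \Phi_{\zeta_j(\xi_P)} \circ \zeta_j, \qquad
\mu_P := \prod_{j \leq m} \mu_{\zeta_j(\xi_P)} \leq 1 \qquad (P \in Z').
\]
By \eqref{inSigma} and Lemma \ref{twovariables}, we have
$\log|G_P| \leq O(\Omega)$ on $|y| \leq 1$, and the matrix
$(\mu_{P'}G_P(\xi_{P'}))$ differs from the identity by at most
$\exp(-(\log M)^2)$ in each entry. Its size is $M^{O(1)}$. It therefore
remains strictly diagonally dominant, and so invertible, when each
$G_P$ is replaced by its approximation.

Thus the values of the functions \eqref{mixedmonomials} on $Z'$ form a
matrix of rank $|Z'|$. For some single $\nu$, the values of the
$y^\nu x^\gamma$ have rank at least $e^{-2n}|Z'|$. Their matrix comes
from that of the $x^\gamma$ by multiplying each row by a scalar, so the
latter has rank at least as large.
\end{proof}

\section{Bounding the number of primes.} \label{determinant}

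We can now prove Proposition \ref{proper}. By compactness, a fixed
finite collection of the neighborhoods $\mc{V}$ of Proposition
\ref{rank} covers all the points $\xi_P$. One of them contains $\xi_P$
for a positive proportion of the $P \in Z$. Let $s_0,\dots,s_l$ be the
corresponding forms, of weight $\kappa$ and degree $d$. There are then
an integer $R \gg |Z|$, elements $P_1,\dots,P_R$ of $Z$, and monomials
$\mathfrak{m}_1,\dots,\mathfrak{m}_R$ in $s_0,\dots,s_l$ of a common
degree $\nu \ll \Omega$, such that
\[
\Theta := \det\left( M^{3d\nu}\,\mathfrak{m}_j(A_i,d\alpha_{P_i}) \right)_{1 \leq i,j \leq R} \neq 0.
\]
Here $A_i$ is the abelian variety belonging to $P_i$. The determinant
is an element of the generic fiber of the metrized line bundle
\[
\bigotimes_{i \leq R} \mc{L}_{A_i}^{\kappa\nu}
\]
over the ring of integers of $K$, where $\mc{L}_{A_i}$ is formed from
the N\'eron model of $A_i$. By the definition of the Faltings height,
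\begin{equation} \label{productformula}
\sum_{\mathfrak{p}} \mathrm{ord}_\mathfrak{p}(\Theta)\log \mathrm{N}\mathfrak{p}
= \sum_{\sigma : K \rightarrow \mbc} \log\|\Theta\|_\sigma
+ [K:\mbq]\,\kappa\nu\sum_{i \leq R} h(A_i).
\end{equation}

We first bound the right side. By Lemmas \ref{basic} and \ref{forms},
each entry of the matrix has norm at most $\exp(O(\Omega\log M))$ at
every complex embedding. Since $\log R \ll \log M$ and
$h(A_i) \leq O(\log M)$, the right side of \eqref{productformula} is at
most
\[
O\left( [K:\mbq]\,R\,\Omega\log M \right).
\]

On the left side every term is non-negative. Indeed, the $A_i$ are
semistable, the forms are defined over $\mbz$ on the compactification,
and $M^3\alpha_{P_i}$ extends to the N\'eron model, so all the entries
are integral.

Now let $p \leq X$ be a prime with $p \nmid 6\Delta_E$ and
$a_p \in \mc{A}$, and let $\mathfrak{p}$ lie above $p$. Trivialize each
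$\mc{L}_{A_i}$ at $\mathfrak{p}$. Pairs with isomorphic reductions give
rows which are proportional modulo $\mathfrak{p}$. By Proposition
\ref{collapse} and \eqref{fewclasses}, the matrix has rank $O(R/X)$
modulo $\mathfrak{p}$. As $X$ is large, it follows that
\[
\mathrm{ord}_\mathfrak{p}(\Theta) \geq R/2.
\]
This holds for every $\mathfrak{p}$ above $p$, and $p$ is unramified in
$K$. These primes therefore contribute at least
$\frac{1}{2}[K:\mbq]R\log p$ to \eqref{productformula}. Dividing by
$[K:\mbq]R$, we obtain
\[
\sum_{\substack{p \leq X, \; p \nmid 6\Delta_E \\ a_p \in \mc{A}}} \log p
\ll \Omega\log M = M^{3/2}|\mc{U}|^{1/2}(\log M)^{11}.
\]
Finally, $M \ll X^{1/2+\delta}$ and $|\mc{U}| \ll (H+1)X^{2\delta}$, so
the right side is $O((H+1)^{1/2}X^{3/4+3\delta})$. This proves
Proposition \ref{proper}, and with it Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{charles} F. Charles, Birational boundedness for holomorphic
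symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate
conjecture, \emph{Ann. of Math.} 184 (2016), 487--526.

\bibitem{duke} W. Duke, Elliptic curves with no exceptional primes,
\emph{C. R. Acad. Sci. Paris S\'er. I} 325 (1997), 813--818.

\bibitem{elkies} N. Elkies, Distribution of supersingular primes,
\emph{Ast\'erisque} 198--200 (1991), 127--132.

\bibitem{faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983),
349--366.

\bibitem{fc} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian
varieties}, Springer, 1990.

\bibitem{gtw} A. Gafni, J. Thorner and P.-J. Wong, Almost all primes
satisfy the Atkin--Serre conjecture and are not extremal, \emph{Res.
Number Theory} 7 (2021).

\bibitem{gallagher} P. X. Gallagher, A larger sieve, \emph{Acta Arith.}
18 (1971), 77--81.

\bibitem{hb} D. R. Heath-Brown, The density of rational points on
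curves and surfaces, \emph{Ann. of Math.} 155 (2002), 553--595.

\bibitem{jones} N. Jones, Almost all elliptic curves are Serre curves,
\emph{Trans. Amer. Math. Soc.} 362 (2010), 1547--1570.

\bibitem{ks} M. Kuga and I. Satake, Abelian varieties attached to
polarized $K_3$-surfaces, \emph{Math. Ann.} 169 (1967), 239--242.

\bibitem{lt} S. Lang and H. Trotter, \emph{Frobenius distributions in
$GL_2$-extensions}, Lecture Notes in Math. 504, Springer, 1976.

\bibitem{laurent} M. Laurent, Sur quelques r\'esultats r\'ecents de
transcendance, \emph{Ast\'erisque} 198--200 (1991), 209--230.

\bibitem{liu} B. Liu, Zero-free half-planes for Hecke $L$-functions
over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem{masser} D. Masser, \emph{Elliptic functions and
transcendence}, Lecture Notes in Math. 437, Springer, 1975.

\bibitem{mms} M. R. Murty, V. K. Murty and N. Saradha, Modular forms
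and the Chebotarev density theorem, \emph{Amer. J. Math.} 110 (1988),
253--281.

\bibitem{omeara} O. T. O'Meara, \emph{Introduction to quadratic forms},
Springer, 1963.

\bibitem{openai} OpenAI, The Quasi-Riemann Hypothesis: a zero-free
half-plane $\mathrm{Re}\, s > 7/8$, preprint, 2026.

\bibitem{rt} J. Rouse and J. Thorner, The explicit Sato--Tate
conjecture and densities pertaining to Lehmer-type questions,
\emph{Trans. Amer. Math. Soc.} 369 (2017), 3575--3604.

\bibitem{salberger} P. Salberger, Counting rational points on
projective varieties, \emph{Proc. London Math. Soc.} 126 (2023),
1092--1133.

\bibitem{serre72} J.-P. Serre, Propri\'et\'es galoisiennes des points
d'ordre fini des courbes elliptiques, \emph{Invent. Math.} 15 (1972),
259--331.

\bibitem{serre81} J.-P. Serre, Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981), 123--201.

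\bibitem{tz} J. Thorner and A. Zaman, A Chebotarev variant of the
Brun--Titchmarsh theorem and bounds for the Lang--Trotter conjectures,
\emph{Int. Math. Res. Not.} (2018), 4991--5027.

\bibitem{zywina} D. Zywina, Bounds for the Lang--Trotter conjectures,
\emph{Contemp. Math.} 655 (2015), 235--256.

\end{thebibliography}

\end{document}
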